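\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb}

\newcommand\MM{{\mathcal M}}
\newcommand\NN{{\mathcal N}}
\newcommand\EE{{\mathcal E}}
\newcommand\KK{{\mathcal K}}
\newcommand\PP{{\mathcal P}}
\newcommand\VV{{\mathcal V}}
\newcommand\ZZ{{\mathcal Z}}
\newcommand\OO{{\mathcal O}_2}
\newcommand\CCC{{\mathbb C}}
\newcommand\Tr{\mathrm{Tr}}
\newcommand\dist{\mathrm{dist}}
\newcommand\res{\mathord{\upharpoonright}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{conditions}[theorem]{Conditions}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{{\bf Proof.}}{\hfill$\Box$\medskip}
\newenvironment{proofof}[1]{\medskip\textbf{Proof of #1.}}{\hfill$\Box$\medskip}

\begin{document}

\title{A Simple C*-Algebra without\\ Type II Representations}
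\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming $\diamondsuit$, we construct a C*-algebra which is not of
type I and has no representation of type II. So the type II part of
Glimm's theorem cannot be extended in ZFC to nonseparable algebras.
\end{abstract}

\section{Introduction}
\label{sec-intro}
Representations are unital and nonzero throughout. The \emph{type} of a
representation $\pi$ of a C*-algebra $A$ is the type of the von Neumann
algebra $\pi(A)''$, and $\pi_\sigma$ denotes the GNS representation
of a state $\sigma$.

Glimm \cite{Gl} proved that a separable C*-algebra which is not of type I
has factor representations of type II, factor representations of type III,
and inequivalent irreducible representations with the same kernel.
Sakai removed separability from the statement about type III; see
\cite{Sa}\S4.6. The statement about irreducible representations fails
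for nonseparable algebras: Akemann and Weaver \cite{AW} constructed a
counterexample to Naimark's problem from $\diamondsuit$, and a ZFC example
is given in \cite{OA}. That example is simple and has a trace, so it has a
representation of type II.

The statement about type II was left open by Sakai's work:
must every C*-algebra which is not of type I have a type II factor
representation? See \cite{AB} and \cite{Bl}\S IV.1.5.
Anderson and Bunce \cite{AB} used CH to produce one for the Calkin algebra.
We know of no earlier counterexample under any set-theoretic hypothesis.
Our main result, proved in Section \ref{sec-constr}, is:

\begin{theorem}
\label{thm-main}
If $\diamondsuit$ holds, then there is a unital, simple, nuclear, purely
infinite C*-algebra $A$ of density $\aleph_1$ which has no representation
of type II, factorial or not. Moreover, $A$ has an irreducible
representation on a separable Hilbert space.
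\end{theorem}

This $A$ is not of type I, being simple, unital, and infinite dimensional.
Its bidual is the sum of a type I algebra and a type III algebra.
Some hypothesis beyond ZFC is needed for the theorem, since in Section
\ref{sec-ma} we show:

\begin{proposition}
\label{prop-ma}
Assume $\mathrm{MA}(\aleph_1)$. Let $H$ be separable, and let
$A \subseteq B(H)$ be a unital irreducible C*-algebra of density at most
$\aleph_1$ containing no nonzero compact operator. Then $A$ has a type II
factor representation.
\end{proposition}

So, for simple unital algebras of density $\aleph_1$ acting irreducibly on
$\ell^2$, the type II part of Glimm's theorem is independent of ZFC.
We do not answer the following:

\begin{question}
With no restriction on the density, does ZFC alone yield a C*-algebra
which is not of type I and has no type II factor representation?
\end{question}

Our method comes from the construction of Aronszajn compacta by Hart and
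Kunen \cite{HK}\S5. They build an inverse limit of metric compacta while
prescribing which points may ever be expanded; every other point keeps a
singleton fiber to the end. A successor step passes to the closure of the
graph of a function with one discontinuity. In the zero dimensional case,
this function is defined separately on each difference
$K_n \backslash K_{n+1}$ of a decreasing sequence of clopen sets.
At limits, they read off the $\diamondsuit$ guess first, and then choose
branches through a tree so that the expansions do not conflict with
countably many commitments.

We do the same with states in place of points. We expand the intersection
of a decreasing sequence of projections $p_n$ by adjoining operators
defined separately on each $p_n - p_{n+1}$. States which miss the
intersection have singleton fibers, while those which are tracial on it
are forced to be of type III (Section \ref{sec-expand}). We then forbid
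these type III states ever to be expanded. A type II representation would
supply a tree of sequences, each of whose branches carries a normal state
of the forbidden kind (Section \ref{sec-two}), and $\diamondsuit$ captures
the tree. One difference from \cite{HK} is that our countable lists record
what may not be expanded, so the expandable states do not form an
Aronszajn tree.

The use of $\diamondsuit$ to control the representations of a C*-algebra
is due to Akemann and Weaver \cite{AW}, and was developed by Farah and
Hirshberg \cite{FH}. Those constructions use crossed products and
deal with pure states.

\section{Glimm Sequences}
\label{sec-glimm}

\begin{notation}
$\OO$ is the Cuntz algebra, with generating isometries $s_0,s_1$.
For a binary word $\mu$, $s_\mu$ is the corresponding product.
$U_k \cong M_{2^k}$ is the span of the $s_\mu s_\nu^*$ with
$|\mu| = |\nu| = k$; so $\CCC = U_0 \subset U_1 \subset \cdots$.
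The state $\psi$ on $\OO$ is given by
$\psi(s_\mu s_\nu^*) = \delta_{\mu\nu}2^{-|\mu|}$.
``Ucp'' abbreviates ``unital completely positive''.
\end{notation}

\begin{definition}
A C*-algebra is \emph{admissible} iff it is unital, simple, nuclear, and
purely infinite, and contains $\OO$ as a unital subalgebra.
\end{definition}

Admissibility passes to unital inductive limits, and it implies that
$[1] = 0$ in $K_0$. We shall use the following standard facts.
In (F1)--(F3), $A$ is unital, simple, and purely infinite.

\begin{itemize}
\item[F1.] (Cuntz \cite{Cu}; see \cite{Ro}\S4.1.)
Nonzero projections with the same class in $K_0(A)$ are equivalent.
Each nonzero projection dominates infinitely many orthogonal projections
equivalent to it. If $e \ge 0$ and $\|e\| = 1$, then $t^*et = 1$ for some
$t$ with $\|t\| \le 2$.
\item[F2.] (Zhang \cite{Zh}.) In $A$ and in its corners, each positive
element is a norm limit of positive elements with finite spectrum.
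\item[F3.] (Kirchberg; see \cite{Ro}, Proposition 6.3.3.)
If $V : A \to A$ is a nuclear ucp map, $F \subseteq A$ is finite, and
$\varepsilon > 0$, then some isometry $s \in A$ satisfies
$\|s^*as - V(a)\| \le \varepsilon$ for all $a \in F$.
\item[F4.] (Choi and Effros \cite{CE}.) A C*-algebra is nuclear iff its
bidual is injective. In particular, quotients of nuclear algebras are nuclear.
\item[F5.] (Connes \cite{Co}; see \cite{Ta}, Chapter XVI.)
An injective von Neumann algebra of type II$_1$ with separable predual is
the tensor product of its center and the hyperfinite II$_1$ factor $R$.
\item[F6.] (See \cite{OP}.) $\pi_\psi(\OO)''$ is a factor of type III.
\end{itemize}

The point of using $\OO$ is that the trace of $\bigcup_k U_k$ has only
one extension which is still invariant under these matrix algebras.
This is well known:

\begin{lemma}
\label{lemma-unique}
If $\theta$ is a positive functional on $\OO$ and
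$\theta(yx) = \theta(xy)$ for all $x \in \OO$ and $y \in \bigcup_k U_k$,
then $\theta = \theta(1)\psi$.
\end{lemma}
\begin{proof}
The two sides agree on each $U_k$. Let $x = s_\mu s_\nu^*$ with
$|\mu| \ne |\nu|$, and let $e_w = s_ws_w^*$. Then
$\theta(x) = \sum_{|w| = m}\theta(e_wxe_w)$, and each term has modulus at
most $2^{-m}\theta(1)$. For large $m$, a nonzero term requires
$w = \mu w' = \nu w''$, where one of $w',w''$ is an initial segment of the
other. This determines $w$ by periodicity. Hence $\theta(x) = 0$.
\end{proof}

The sets which we expand are described by a variant of the systems of
matrix units in \cite{Gl}.

\begin{definition}
\label{def-block}
Let $A$ be admissible. A \emph{block} of $A$ consists of a nonzero
$*$-homomorphism $\iota : U_k \to A$ and a finite dimensional abelian
C*-algebra $C \subseteq A$ with unit $p = \iota(1)$, such that $C$ commutes
with $\iota(U_k)$ and every projection in $B = C^*(\iota(U_k), C)$
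has class $0$ in $K_0(A)$. We denote the block by $B$, and attach the same
primes or subscripts to $B,\iota,k,C,p$.
A block $B'$ \emph{refines} $B$ iff $k' > k$, $p' \le p$, $p'$ commutes
with $B$, $Cp' \subseteq C'$, and $\iota(x)p' = \iota'(x)$ for $x \in U_k$.
\end{definition}

\begin{definition}
A \emph{Glimm sequence} in $A$ is a sequence $\vec B$ of blocks $B_n$, for
$n \in \omega$, such that each $B_{n+1}$ refines $B_n$ and
$\dist(p_nap_n, B_n) \to 0$ for all $a \in A$.
A state $\sigma$ of $A$ \emph{misses} $\vec B$ iff
$\sigma(a^*p_na) \to 0$ for all $a \in A$; that is,
$\pi_\sigma(p_n) \to 0$ strongly.
A state $\sigma$ of an algebra $A' \supseteq A$ is \emph{central} for
$\vec B$ iff $\sigma(p_n) = 1$ and $\sigma(ba) = \sigma(ab)$ whenever
$n \in \omega$, $b \in B_n$, and $a \in A'$.
\end{definition}

The central states of a unital $A'$ form a weak* compact convex set.

\section{Expanding a Glimm Sequence}
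\label{sec-expand}

The next lemma is our successor step. Item (1) is the analog of having a
singleton fiber.

\begin{lemma}
\label{lemma-expand}
Assume that $A$ is separable and admissible, and that $\vec B$ is a Glimm
sequence in $A$ which is missed by some pure state $\varphi$.
Then there is a separable admissible $A' \supseteq A$, with the same unit,
such that for all states $\sigma$ of $A'$:
\begin{itemize}
\item[1.] If $\sigma\res A$ misses $\vec B$, then
$\pi_\sigma(A')'' = \pi_\sigma(A)''$.
\item[2.] If $\sigma$ is central for $\vec B$, then $\pi_\sigma(A')''$ is
of type III.
\end{itemize}
\end{lemma}
\begin{proof}
Let $d_n = p_n - p_{n+1}$. We first choose $*$-homomorphisms
$\lambda_n : \OO \to d_nAd_n$ whose ranges commute with $C_n$, such that
$\lambda_n(x) = \iota_n(x)d_n$ for $x \in U_{k_n}$.
Let $c$ be a minimal projection of $C_n$ with $r = cd_n \ne 0$.
For each nonzero projection $e \in U_{k_n}$, the projection
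$\iota_n(e)r$ is nonzero. It has class $0$, being the difference of a
projection in $B_n$ and one in $B_{n+1}$. By (F1), $r$ is equivalent to $1$,
so $\OO$ embeds unitally into $rAr$. By (F1) again, the restriction of this
embedding to $U_{k_n}$ is unitarily equivalent in $rAr$ to
$\iota_n(\cdot)r$, so we may take the two to be equal.
Now sum over $c$ to get $\lambda_n$.

Let $A^+$ be the universal C*-algebra generated by a unital copy of $A$ and
a $*$-homomorphism $\lambda$ from $\OO$, subject to $\lambda(1) = p_0$
and the following, for all $n$:
\[
[\lambda(\OO), C_n] = 0, \qquad
\lambda(x)d_n = \lambda_n(x) \ \ (x \in \OO), \qquad
\lambda(x)p_n = \iota_n(x) \ \ (x \in U_{k_n}).
\]
Since $\pi_\varphi(p_n) \to 0$, the strong sum
$\sum_n \pi_\varphi\circ\lambda_n$ satisfies these relations.
So $A^+ \ne 0$. Let $A'$ be any simple quotient of $A^+$. It is separable,
and it contains $A$ because $A$ is simple.

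Now consider any representation of $A^+$, which we omit from the notation.
Let $\MM = A''$ and $\NN = (A^+)''$. Let $p$ be the strong limit of the
$p_n$, and let $z$ be its central support in $\MM$. Then $p$ commutes with
$\lambda(\OO)$ and with each $B_n$, and
\[
\lambda(x)(1-p) = \sum_n \lambda_n(x) \in \MM. \tag{$*$}
\]
So $\NN$ is generated by $\MM$ and $\lambda(\OO)p$. It follows that $z$ is
also the central support of $p$ in $\NN$, that $\NN(1-z) = \MM(1-z)$,
and that $p\NN p$ is generated by $p\MM p$ and $\lambda(\OO)p$.
Since $\vec B$ is a Glimm sequence, $pAp$ lies in the norm closure of
$\bigcup_n B_np$. Also, $\iota_n(x)p = \lambda(x)p$.
Thus, if $D$ is the abelian C*-algebra generated by the increasing union
$\bigcup_n C_np$, then $p\NN p$ is generated by the representation
$x \otimes c \mapsto \lambda(x)c$ of $\OO \otimes D$.

By (F4), $p\NN p$ is injective, and hence so is $\NN z$.
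Likewise $\MM(1-z)$ is injective. Applying this to the universal
representation shows that $A^+$ and $A'$ are nuclear.

For (1) and (2), use the representation $\pi_\sigma$, with cyclic vector $\xi$.

For (1): We have $pa\xi = 0$ for all $a \in A$, so $z\xi = 0$.
Hence $z = 0$ and $\NN = \MM$. Note also that $\xi$ is then cyclic for $A$,
so by $(*)$, $\sigma$ is determined by $\sigma \res A$.

For (2): Here $p\xi = \xi$, so $z = 1$ and $\xi$ is cyclic for $p\NN p$ on
the range of $p$. If $y \in U_{k_m}$ and $a \in A'$, then
\[
\sigma(\lambda(y)a) = \sigma(\iota_m(y)a) = \sigma(a\iota_m(y))
= \sigma(a\lambda(y)).
\]
So for each positive $c \in C_n$, Lemma \ref{lemma-unique} applies to
$x \mapsto \sigma(\lambda(x)c)$, and gives
$\sigma(\lambda(x)c) = \psi(x)\sigma(c)$. Thus $\xi$ induces a product state
on $\OO \otimes D$, and $p\NN p$ is the tensor product of
$\pi_\psi(\OO)''$ with an abelian algebra. By (F6) it is of type III,
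and so is $\NN$, since $z = 1$.

It remains to see that $A'$ is purely infinite; this is an excision argument,
as in \cite{AAP}. By the proof of (1), $\varphi$ has a unique extension to a
state $\varphi'$ of $A'$, and its cyclic vector is cyclic for $A$.
Fix a nonzero positive $x \in A'$. Since $\pi_{\varphi'}$ is faithful, there is
an $a \in A$ with $\varphi'(a^*xa) = 1$. Let $y = a^*xa - 1$.
Let $L = \{l \in A : \varphi(l^*l) = 0\}$, and let
$\langle 1 - e_n : n \in \omega\rangle$ be an approximate unit of
$L \cap L^*$. Then $\|e_n\| = 1$, and $le_n \to 0$ for $l \in L$.

We claim that $\|e_nye_n\| \to 0$. If not, there are states $\theta_n$ such
that the functionals $\theta_n(e_n \cdot e_n)$ have a cluster point
$\theta$ with $\theta(y) \ne 0$. But $\theta$ vanishes on $L + L^*$, which is
$\ker\varphi$ because $\varphi$ is pure. So $\theta \res A$ is a multiple of
$\varphi$, and $\theta$ is a multiple of $\varphi'$, whereas $\varphi'(y) = 0$.

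Fix $n$ with $\|e_nye_n\| < 1/4$, and by (F1) fix $t \in A$ with
$\|t\| \le 2$ and $t^*e_n^2t = 1$. Then
$(ae_nt)^*x(ae_nt) = 1 + t^*e_nye_nt$ is invertible, as required.
\end{proof}

\section{Blocks in Type II Representations}
\label{sec-two}

In this section, $A$ is admissible, not necessarily separable, and $\pi$ is
a representation of $A$ of type II. We identify $A$ with $\pi(A)$, and let
$\MM = A''$. Then $\MM$ is injective by (F4), and properly infinite because
it contains $\OO$. Fix a faithful normal semifinite trace $\Tr$ on $\MM$,
and let $\|x\|_2 = \Tr(x^*x)^{1/2}$. We write $Z(\MM)$ for the center.
We shall often use the fact that a finite dimensional C*-algebra is
spanned by a finite group of unitaries.

\begin{definition}
A block $B$ \emph{fits} a projection $f \in \MM$ iff $0 < \Tr(f) < \infty$,
$f \le p$, $f$ commutes with $B$, and $Cf \subseteq Z(\MM)f$.
A \emph{singular set} is a weak* compact convex set of positive functionals
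on $A$, all of which vanish on the central support of $\pi$ in $A^{**}$.
\end{definition}

Our goal is the following lemma, which produces one more term of a Glimm
sequence while hardly moving $f$.

\begin{lemma}
\label{lemma-refine}
Assume that $B$ fits $f$, $F \subseteq A$ is finite, $\KK$ is a singular
set, and $\varepsilon > 0$. Then there are a block $B'$ refining $B$ and a
projection $f'$ such that:
\begin{itemize}
\item[1.] $B'$ fits $f'$, and $\|f' - f\|_2 < \varepsilon$.
\item[2.] $\dist(p'ap', B') < \varepsilon$ for all $a \in F$.
\item[3.] $\theta(p') < \varepsilon$ for all $\theta \in \KK$.
\end{itemize}
\end{lemma}

Fix $B,f,F,\KK$ as in the lemma. Rescaling and enlarging $F$, we may assume
that $F$ lies in the unit ball, is closed under adjoints, and contains $1$
and a finite group $G$ of unitaries of $B$ which spans $B$.
Let $\NN = f\MM f$; this is injective and of type II$_1$, and
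$Z(\NN) = Z(\MM)f$. We approximate first in the trace norm, then in the
operator norm, and then we move the approximation into $A$.

\begin{definition}
An \emph{enlargement} is an algebra $\EE = C^*(\kappa(U_{k'}), \ZZ)$, where
$k' > k$, $\kappa : U_{k'} \to \NN$ is a $*$-homomorphism with
$\kappa(x) = \iota(x)f$ for $x \in U_k$, and $\ZZ$ is a finite dimensional
C*-algebra with $Cf \subseteq \ZZ \subseteq Z(\NN)$.
\end{definition}

\begin{lemma}
\label{lemma-enlarge}
For each $\eta > 0$, there is an enlargement $\EE$ such that each $faf$,
for $a \in F$, is within $\eta$ of $\EE$ in $\|\cdot\|_2$.
\end{lemma}
\begin{proof}
Write $\NN = \iota(U_k)f \otimes \NN_0$, and let $T$ be the center-valued
trace of $\NN_0$. Choose a separable C*-algebra $D \subseteq \NN_0$
containing $Cf$, the matrix entries of the $faf$, and a unital copy of
$\bigcup_m U_m$. By Dixmier's averaging theorem, we may enlarge $D$ so that
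for each $x \in D$, $T(x)$ is in the norm closed convex hull of the
conjugates of $x$ by unitaries of $D$. Let $\NN_1$ be the weak closure of
$D$. It is of type II$_1$ and has separable predual. It is injective,
being the range of a conditional expectation on $\NN_0$.

If $z \in Z(\NN_1)$, then $T(z) \in \NN_1$ and
$\Tr(zx) = \Tr(zT(x)) = \Tr(T(z)x)$ for all $x \in D$, so $z = T(z)$.
Thus $Z(\NN_1) \subseteq Z(\NN)$. Now apply (F5) to $\NN_1$, and approximate
the matrix entries using a matrix algebra $M_{2^{k'-k}} \subseteq R$ and a
finite dimensional $\ZZ \subseteq Z(\NN_1)$ containing $Cf$.
\end{proof}

Each enlargement $\EE$ has a unital embedding $j : \EE \to \OO \subseteq A$.

\begin{lemma}
\label{lemma-room}
Given such $\EE$ and $j$, and a projection $r \in \MM$ of finite trace,
there is a $w \in \MM$ such that $w^*w = f$, $rw = 0$, and $j(x)w = wx$ for
all $x \in \EE$.
\end{lemma}
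\begin{proof}
Replacing $r$ by the join of finitely many conjugates, assume that $r$
commutes with $j(\EE)$. Let $e^l_{st}$ be matrix units for $\EE$, where $l$
indexes the summands. Each $j(e^l_{11})$ is equivalent to $1$, and $r$ is
finite, so $zj(e^l_{11})(1-r)$ is infinite for every nonzero central
projection $z$. By comparison, there is a $w_l$ with
$w_l^*w_l = e^l_{11}$ and $w_lw_l^* \le j(e^l_{11})(1-r)$.
Let $w = \sum_{l,s} j(e^l_{s1})w_le^l_{1s}$.
\end{proof}

The approximation in Lemma \ref{lemma-enlarge} is good in operator norm
off a projection of small trace. We cannot simply discard that projection,
since it need not commute with $\EE$. Instead, we rotate it gradually into
another part of $\MM$. The gradual rotation is Berg's technique \cite{Be};
compare the quasicentral approximate units of \cite{Ar}.

\begin{lemma}
\label{lemma-rotate}
For each $\delta > 0$, there are an enlargement $\EE$, a ucp map
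$\Phi : A \to \EE$ with $\Phi(b) = bf$ for $b \in B$, and a $v \in \MM$,
such that $v^*v = f$, $\|v - f\|_2 \le \delta$, and
$\|v^*av - \Phi(a)\| \le 3\delta$ for all $a \in F$.
\end{lemma}
\begin{proof}
Fix an integer $m \ge 2\pi/\delta$, and then $\eta > 0$ with
$4|F|^m\eta^2 \le \delta^4$. Take $\EE$ from Lemma \ref{lemma-enlarge},
and let $\Phi(a)$ be the image of $faf$ under the trace preserving
conditional expectation onto $\EE$. Then $\|faf - \Phi(a)\|_2 \le \eta$
for $a \in F$.

By (F3), fix an isometry $s \in A$ with $\|s^*as - j(\Phi(a))\| \le \delta$
for $a \in F$. Apply Lemma \ref{lemma-room}, with $r$ the join of the range
projections of the $s^*af$ for $a \in F$, to get $w_0$. Let $w = sw_0$.
Then $w^*w = f$, and for $a \in F$ we have $faw = 0$ and
$\|w^*aw - \Phi(a)\| \le \delta$.

Let $g_0 \in \NN$ be the spectral projection of
$\sum_{a \in F}|faf - \Phi(a)|^2$ for $(\delta^2, \infty)$. Then
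$\Tr(g_0) \le |F|\eta^2/\delta^2$ and
$\|(faf - \Phi(a))(f - g_0)\| \le \delta$.
Let $g_{i+1}$ be the join of the range projections of the $\Phi(a)g_i$ for
$a \in F$. Then $g_i \le g_{i+1}$ and $\Tr(g_{i+1}) \le |F|\,\Tr(g_i)$, so
$\Tr(g_{m-1}) \le \delta^2/4$. Partition $f$ into the projections
$l_0 = g_0$, $l_i = g_i - g_{i-1}$ for $0 < i < m$, and $l_m = f - g_{m-1}$.
Since $F = F^*$, each $\Phi(a)$, for $a \in F$, is tridiagonal with respect
to this partition. Let
\[
c = \sum_{i \le m}\sin\Big(\frac{\pi i}{2m}\Big)\,l_i, \qquad
d = \sum_{i \le m}\cos\Big(\frac{\pi i}{2m}\Big)\,l_i, \qquad
v = c + wd.
\]
The commutators of $\Phi(a)$ with $c$ and with $d$ have norm at most $\pi/m$.
Since $c^2 + d^2 = f$, it follows that
$c\Phi(a)c + d\Phi(a)d$ is within $\delta$ of $\Phi(a)$.

Now $v^*av = cac + dw^*awd$ for $a \in F$; in particular, $v^*v = f$.
The first term is within $\delta$ of $c\Phi(a)c$ because $g_0c = 0$, and
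the second is within $\delta$ of $d\Phi(a)d$. Finally,
$(v - f)l_m = 0$, so $\|v - f\|_2 \le 2\,\Tr(g_{m-1})^{1/2} \le \delta$.
\end{proof}

\begin{lemma}
\label{lemma-lift}
Given $\delta,\EE,\Phi,v$ as in Lemma \ref{lemma-rotate}, there are a
$*$-homomorphism $\rho : \EE \to A$ and a partial isometry $v' \in \MM f$
such that, with $q = \rho(f)$:
\begin{itemize}
\item[1.] Every projection in $\rho(\EE)$ has class $0$ in $K_0(A)$.
\item[2.] $\|qaq - \rho(\Phi(a))\| \le 4\delta$ for all $a \in F$.
\item[3.] $\theta(q) \le \delta$ for all $\theta \in \KK$.
\item[4.] $\|v' - v\|_2 \le \delta$, and $\rho(x)v' = v'x$ for all $x \in \EE$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $g = vv^*$ and $\tau(x) = \Tr(v^*xv)$. Let $\Gamma$ be a finite group of
unitaries spanning $\EE$. Limits of operators below are in the strong*
topology of $\MM$, and all nets are bounded.

Take $w$ from Lemma \ref{lemma-room}. The partial isometry $vw^*$ has finite
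initial and final projections, so it extends to a unitary $W \in \MM$.
Then $\rho_\infty(x) = Wj(x)W^*$ satisfies $\rho_\infty(x)v = vx$, and so
commutes with $g$. By Kaplansky's density theorem, $W$ is a limit of
unitaries of $A$. Conjugating $j$ by these gives unital $*$-homomorphisms
$\rho_i : \EE \to A$ converging pointwise to $\rho_\infty$.

Next, view $\MM$ as a direct summand of $A^{**}$, and choose positive
contractions $h_i \in A$ converging $\sigma$-strongly to $g$ in $A^{**}$.
Then $\theta(h_i) \to 0$ for each $\theta \in \KK$. Every Radon probability
measure on $\KK$ has a barycenter in $\KK$, so the affine functions
$\theta \mapsto \theta(h_i)$ tend weakly to $0$ in $C(\KK)$.
Passing to convex combinations of tails, we may assume that they tend to $0$
uniformly. We may also assume that the two nets have the same index set. Let
\begin{gather*}
x_{a,i} = h_i\big(a - \rho_i(\Phi(a))\big)h_i, \qquad
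y_i = (1 - h_i)^2 + \sum_{a \in F}(|x_{a,i}| - 3\delta)_+^2, \\
\bar y_i = \frac{1}{|\Gamma|}\sum_{u \in \Gamma}\rho_i(u)y_i\rho_i(u)^*.
\end{gather*}
The limit of $x_{a,i}$ is $v(v^*av - \Phi(a))v^*$, which has norm at most
$3\delta$. So $y_i$ and $\bar y_i$ both tend to $1 - g$, and
$\tau(\bar y_i) \to 0$.

Let $\eta \in (0,1)$ be small; at this point $\EE$ and $\Gamma$ are already
fixed. Fix $i$ such that $\tau(\bar y_i) < \eta^2$, $\theta(h_i) < \eta$ for
$\theta \in \KK$, and $\|\rho_i(u)v - vu\|_2 < \eta$ for $u \in \Gamma$.
The element $\bar y_i$ lies in $A \cap \rho_i(\EE)'$. This algebra is
isomorphic to the direct sum of the corners of $A$ by the $\rho_i(e^l_{11})$,
where the $e^l_{st}$ are matrix units of $\EE$. By (F2), it contains a
positive $y$ with finite spectrum such that $\|y - \bar y_i\| < \eta^2$.
Let $q$ be the spectral projection of $y$ for $[0,\eta]$. Then
$\|q\bar y_iq\| \le 2\eta$ and
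$\tau(1-q) \le \tau(y)/\eta \le (1 + \Tr(f))\eta$.

We now shrink $q$ to correct its $K_0$ classes. By (F1), each nonzero
$q\rho_i(e^l_{11})$ dominates infinitely many orthogonal copies of itself.
Removing any one copy leaves a projection of class $0$. The copies correspond
to orthogonal projections of $A \cap \rho_i(\EE)'$, on which $\tau$ tends to
$0$. So we may assume that each $q\rho_i(e^l_{11})$ has class $0$, while
\[
\|q\bar y_iq\| \le 2\eta, \qquad \tau(1 - q) \le (2 + \Tr(f))\eta.
\]
Let $\rho(x) = q\rho_i(x)$. Then (1) holds.

Let $\gamma = (2|\Gamma|\eta)^{1/2}$. Since $y_i \le |\Gamma|\bar y_i$, we
have $\|(1 - h_i)q\| \le \gamma$ and $\|x_{a,i}q\| \le 3\delta + \gamma$.
Therefore $\|qaq - \rho(\Phi(a))\| \le 3\delta + 5\gamma$ and
$q \le h_iqh_i + 2\gamma \le h_i + 2\gamma$. Since $\KK$ is bounded,
(2) and (3) hold if $\eta$ is small enough.

For (4), let $S = |\Gamma|^{-1}\sum_{u \in \Gamma}\rho(u)vu^*$. This is a
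contraction in $\MM f$ satisfying $\rho(x)S = Sx$ for $x \in \EE$, and
$\|S - v\|_2 \le \eta + \tau(1-q)^{1/2}$. Let $S = v'|S|$ be its polar
decomposition. Then $\rho(x)v' = v'x$, and
\[
\|v' - S\|_2 \le \|f - |S|\,\|_2 \le \|v^*v - S^*S\|_2 \le 2\|S - v\|_2.
\]
So (4) also holds if $\eta$ is small enough.
\end{proof}

\begin{proofof}{Lemma \ref{lemma-refine}}
Apply Lemmas \ref{lemma-rotate} and \ref{lemma-lift} with a small $\delta$.
We need only perturb $\rho(\EE)$ so that it refines $B$.
For $u \in G$, the element $\rho(uf)$ is a unitary of $qAq$ within $4\delta$
of $quq$. Expanding the square gives $\|uq - \rho(uf)\|^2 \le 8\delta$. So
\[
T = \frac{1}{|G|}\sum_{u \in G}u\rho(uf)^* \in Aq
\]
satisfies $\|T - q\| \le (8\delta)^{1/2}$, and $bT = T\rho(bf)$ for $b \in B$.
For small $\delta$, $T^*T$ is invertible in $qAq$. Let $t = T(T^*T)^{-1/2}$.
Then $t^*t = q$ and $bt = t\rho(bf)$ for $b \in B$, and
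$\|t - q\| \to 0$ as $\delta \to 0$.

With $\EE = C^*(\kappa(U_{k'}), \ZZ)$, define
\[
\iota'(x) = t\rho(\kappa(x))t^*, \qquad C' = t\rho(\ZZ)t^*, \qquad
p' = tt^*, \qquad f' = (tv')(tv')^*.
\]
Since $qv' = v'$, $f'$ is a projection below $p'$. We have
$\|tv' - f\|_2 \le 2\delta + \|t - q\|\,\|f\|_2$, so
$\|f' - f\|_2 < \varepsilon$ and $f' \ne 0$ when $\delta$ is small.
Then $B' = t\rho(\EE)t^*$ is a block. It refines $B$ because
$bp' = p'b = t\rho(bf)t^*$ for $b \in B$.
By Lemma \ref{lemma-lift}(4), $f'$ commutes with $B'$; and if
$zf \in \ZZ$ with $z \in Z(\MM)$, then $t\rho(zf)t^*f' = zf'$.
Thus $B'$ fits $f'$. Finally, $t^*at$ is within $2\|t - q\|$ of $qaq$ for
$a \in F$, and $p'$ is within $2\|t - q\|$ of $q$. So for small $\delta$,
(2) and (3) follow from the same items of Lemma \ref{lemma-lift}.
\end{proofof}

\section{Constructing the Algebra}
\label{sec-constr}

Assume $\diamondsuit$. Fix functions
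$\Theta_\beta : \beta^{<\omega} \to \beta \times \beta$, for
$0 < \beta < \omega_1$, such that for every
$\Theta : \omega_1^{<\omega} \to \omega_1 \times \omega_1$, the set of $\beta$
with $\Theta \res \beta^{<\omega} = \Theta_\beta$ is stationary.

We build $A = A_{\omega_1}$ as the union of a chain of separable algebras
$A_\alpha$. Since CH holds, we may list the blocks of $A_\alpha$ as
$\{B(\alpha,\xi) : \xi < \omega_1\}$ as soon as $A_\alpha$ is defined.
Then $\Theta_\beta$ labels the tree $\beta^{<\omega}$ with blocks of
$A_\beta$. We also build sets $\PP_\alpha$ of states which are never to be
expanded after stage $\alpha$.

\begin{definition}
A state $\sigma$ of $A_\beta$ is \emph{protected} iff
$\sigma \res A_\alpha \in \PP_\alpha$ for some countable $\alpha \le \beta$.
A countable limit ordinal $\beta$ is \emph{active} iff for some
$\eta \in \beta^\omega$, the blocks $B(\Theta_\beta(\eta \res n))$, for
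$n \in \omega$, form a Glimm sequence in $A_\beta$ which is missed by every
protected state of $A_\beta$. In that case, $\vec B^\beta$ denotes one such
sequence.
\end{definition}

\begin{conditions}
\label{cond}
We require the following of the $A_\alpha$ \textup($\alpha \le \omega_1$\textup)
and the $\PP_\alpha$ \textup($\alpha < \omega_1$\textup):
\begin{itemize}
\item[1.] The $A_\alpha$ form an increasing chain of admissible algebras with
a common unit, and $A_\alpha$ is separable for $\alpha < \omega_1$.
\item[2.] $A_0 = \OO$ and $\PP_0 = \{\varphi\}$, where $\varphi$ is a pure state.
\item[3.] For limit $\beta$, $A_\beta$ is the completion of
$\bigcup_{\alpha<\beta}A_\alpha$; and $\PP_\beta = \emptyset$ if $\beta < \omega_1$.
\item[4.] If $\beta$ is active, then $A_{\beta+1}$ is obtained from $A_\beta$
and $\vec B^\beta$ by Lemma \ref{lemma-expand}, and $\PP_{\beta+1}$ is the
set of states of $A_{\beta+1}$ which are central for $\vec B^\beta$.
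\item[5.] If $\beta$ is not active, then $A_{\beta+1} = A_\beta$ and
$\PP_{\beta+1} = \emptyset$.
\end{itemize}
\end{conditions}

These conditions describe the recursion. Lemma \ref{lemma-expand} does apply
in (4), since any pure extension of $\varphi$ to $A_\beta$ is protected, and so
misses $\vec B^\beta$. Each $\PP_\alpha$ is weak* compact and convex.
Note that $\bigcup_{\alpha<\omega_1}A_\alpha$ is already complete.

\begin{lemma}
\label{lemma-protect}
If $\alpha < \omega_1$, $\alpha \le \beta \le \omega_1$, and $\sigma$ is a state
of $A_\beta$ with $\sigma \res A_\alpha \in \PP_\alpha$, then
$\pi_\sigma(A_\beta)'' = \pi_\sigma(A_\alpha)''$. This algebra is of type I if
$\alpha = 0$, and of type III otherwise.
\end{lemma}
\begin{proof}
Induct on $\beta \ge \alpha$, and let $\xi$ be the cyclic vector.
If $\beta = \gamma + 1 > \alpha$ and $\gamma$ is active, then
$\sigma \res A_\gamma$ is protected, so
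$\pi_\sigma(A_\beta)'' = \pi_\sigma(A_\gamma)''$ by Lemma
\ref{lemma-expand}(1). Then $\pi_\sigma \res A_\gamma$ is the GNS
representation of $\sigma \res A_\gamma$, and the inductive hypothesis applies.
Inactive steps change nothing.

If $\beta > \alpha$ is a limit, then by the inductive hypothesis, the closure
of $\pi_\sigma(A_\gamma)\xi$ is the same for all $\gamma \in [\alpha,\beta)$,
so it is the whole Hilbert space. Hence each $\pi_\sigma \res A_\gamma$ is a
GNS representation, and $\pi_\sigma(A_\gamma) \subseteq \pi_\sigma(A_\alpha)''$.

It follows that $\pi_\sigma \res A_\alpha$ is the GNS representation of
$\sigma \res A_\alpha$. So the type is given by Condition (2) or by
Lemma \ref{lemma-expand}(2).
\end{proof}

\begin{proofof}{Theorem \ref{thm-main}}
$A$ is admissible and has density at most $\aleph_1$. By Lemma
\ref{lemma-protect}, an extension of $\varphi$ to $A$ gives an irreducible
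representation on the separable Hilbert space of $\pi_\varphi$.
We show that $A$ has no representation of type II; then $A$ is not separable,
by Glimm's theorem.

Suppose that $\pi$ is of type II, and use the notation of Section
\ref{sec-two}. Fix countable dense sets $D_\alpha \subseteq A_\alpha$, for
$\alpha < \omega_1$, forming a continuous increasing chain.
Let $\{(F_\xi, I_\xi) : \xi < \omega_1\}$ list all pairs consisting of a finite
subset of $\bigcup_\alpha D_\alpha$ and a finite subset of $\omega_1$.
Let $\KK_\xi$ be the convex hull of the functionals $x \mapsto \sigma(a^*xa)$,
where $a \in F_\xi$ and $\sigma$ is a state of $A$ with
$\sigma \res A_\alpha \in \PP_\alpha$ for some $\alpha \in I_\xi$.
This is the convex hull of finitely many compact convex sets, so it is compact.
By Lemma \ref{lemma-protect}, each such $\pi_\sigma$ is disjoint from $\pi$.
Thus $\KK_\xi$ is a singular set.

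For $t \in \omega_1^{<\omega}$, we define a block $B_t$ of $A$ which fits a
projection $f_t$. Let $B_\emptyset = \CCC 1$, and let $f_\emptyset$ be any
nonzero projection of finite trace; normalize $\Tr$ so that
$\Tr(f_\emptyset) = 1$. Obtain $B_{t^\frown\xi}$ and $f_{t^\frown\xi}$ by applying
Lemma \ref{lemma-refine} to $B_t$, $f_t$, $F_\xi$, $\KK_\xi$, and
$\varepsilon = 2^{-|t|-2}$. By continuity of $K_0$, each $B_t$ is a block of
some $A_\alpha$ with $\alpha < \omega_1$. Choose $\Theta(t)$ with
$B_t = B(\Theta(t))$.

Now fix a limit $\beta$ such that $\Theta \res \beta^{<\omega} = \Theta_\beta$
and every pair of finite sets $F \subseteq D_\beta$, $I \subseteq \beta$ is
listed with an index below $\beta$. This is possible because the second
requirement holds on a club.

We check that $\beta$ is active. Choose $\eta \in \beta^\omega$ so that the
$F_{\eta(n)}$ increase to $D_\beta$ and the $I_{\eta(n)}$ increase to $\beta$.
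By Lemma \ref{lemma-refine}(2), the $B_{\eta \res n}$ form a Glimm sequence in
$A_\beta$. Let $\sigma$ be a protected state of $A_\beta$. Since
$\PP_\beta = \emptyset$, we have $\sigma \res A_\alpha \in \PP_\alpha$ for some
$\alpha < \beta$. Extending $\sigma$ to $A$ and using Lemma
\ref{lemma-refine}(3), we get $\sigma(a^*p_{\eta \res n}a) \to 0$ for all
$a \in D_\beta$, and hence for all $a \in A_\beta$. So $\sigma$ misses the sequence.

Therefore $\vec B^\beta = \langle B_{\nu \res n} : n \in \omega \rangle$ for some
$\nu \in \beta^\omega$, which may differ from $\eta$. By Lemma
\ref{lemma-refine}(1), the $f_{\nu \res n}$ converge in $L^2(\MM, \Tr)$ to some
$\zeta$ with $\|\zeta\|_2 \ge 1/2$. For $m \ge n$, the projection
$f_{\nu \res m}$ lies below $p_{\nu \res n}$ and commutes with $B_{\nu \res n}$.
Hence $p_{\nu \res n}\zeta = \zeta$, and $b\zeta = \zeta b$ for
$b \in B_{\nu \res n}$. It follows that the state
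$\sigma(a) = \langle a\zeta, \zeta \rangle / \|\zeta\|_2^2$ of $A$ is central for
$\vec B^\beta$. So $\sigma \res A_{\beta+1} \in \PP_{\beta+1}$, and
$\pi_\sigma(A)''$ is of type III by Lemma \ref{lemma-protect}.
But $\sigma$ is the restriction of a normal state of $\MM$, so $\pi_\sigma(A)''$
is isomorphic to a direct summand of $\MM$, and is of type II.
This is a contradiction.
\end{proofof}

\section{Martin's Axiom}
\label{sec-ma}

Under $\mathrm{MA}(\aleph_1)$, a version of Glimm's construction can take care
of $\aleph_1$ elements at once. We use the matrix form of Glimm's lemma
(see \cite{BO}\S1.7): if a unital $A \subseteq B(H)$ contains no nonzero compact
operator, then every ucp map from $A$ to $M_n$ is a pointwise limit of a net of
maps $a \mapsto V^*aV$, where $V : \CCC^n \to H$ is an isometry.

\begin{proofof}{Proposition \ref{prop-ma}}
View $\bigcup_k U_k$ as a weakly dense subalgebra of $R$, and identify $U_k$ with
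$B(\CCC^{2^k})$. Let $\VV_k$ be the set of maps $a \mapsto V^*aV \in U_k$, where
$V$ ranges over a countable dense set of isometries from $\CCC^{2^k}$ into $H$.

A \emph{condition} is a finite set of triples $(a,y,r) \in A \times R \times
(0,\infty)$ such that some $\Phi \in \bigcup_k \VV_k$ satisfies
$\|\Phi(a) - y\| < r$ for all of them. Stronger conditions are larger sets.
This order is $\sigma$-centered, since $\bigcup_k \VV_k$ is countable.
Say that a ucp map $\Psi : A \to R$ \emph{obeys} a condition iff
$\|\Psi(a) - y\| \le r$ for all its triples.

Fix a finite $F \subseteq A$, a contraction $x \in \bigcup_k U_k$, and
$\varepsilon > 0$. We claim that densely many conditions have the following
property: for some contraction $b \in A$, every $\Psi$ obeying the condition
satisfies
\[
\|\Psi(a^*ba') - \Psi(a)^*x\Psi(a')\| < \varepsilon \qquad (a,a' \in F).
\tag{$\dagger$}
\]
Indeed, by Glimm's lemma, any condition has a witness
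$\Phi = V^*(\cdot)V \in \VV_k$ with $k$ so large that $x \in U_k$.
Since $A$ is irreducible, $VxV^*$ is a strong limit of contractions in $A$,
and one of these, $b$, makes $(\dagger)$ true for $\Phi$. Now add the triples
$(c, \Phi(c), r)$ for $c \in F \cup F^*bF$, with $r$ small.

Let $F$ range over the finite subsets of a dense subset of $A$ of size at most
$\aleph_1$, let $x$ range over a countable norm dense set of contractions in
$\bigcup_k U_k$, and let $\varepsilon$ be rational. Take a filter meeting all the
corresponding dense sets. The ucp maps from $A$ to $R$ are compact in the
pointwise ultraweak topology, so some $\Psi$ obeys every condition in the filter.

Let $\Psi = W^*\pi(\cdot)W$ be the minimal Stinespring dilation, with $R$ acting
on $L^2(R)$. The vectors $\pi(a)W\xi$ span a dense subspace, so $(\dagger)$ shows
that each $WxW^*$ is a weak limit of contractions $\pi(b)$.
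Thus $WRW^* \subseteq \pi(A)''$. The projection $e = WW^*$ then lies in
$\pi(A)''$, and it has central support $1$ by minimality. Also
$e\pi(A)''e = WRW^*$, since $\Psi$ takes values in $R$.
Hence $\pi(A)''$ is a factor of type II.
\end{proofof}

\end{document}
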